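\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sig}{\operatorname{Sig}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cg}{$(\mathfrak{G})$}
\newcommand{\cw}{$(\mathfrak{W})$}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Derivatives of Sub-Riemannian Geodesics are $L_2$-H\"older with Exponent of Order $1/\ln s$, and Need Not Be Continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

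\begin{document}
\maketitle

\begin{abstract}
We study how regular the velocity of a sub-Riemannian shortest path must be. Lokutsievskiy and Zelikin showed that in step $s$ it is $L_2$-H\"older continuous with exponent $1/(s-1)$. We obtain the exponent $\kappa/(2\kappa+2\ln(s-1))$, where $\kappa=2.678\ldots$ solves $\kappa=1+\ln 2\kappa$, with a uniform bound that is linear in the length. Examples in Carnot groups show that this exponent is asymptotically optimal, including the constant. We also construct a shortest path in a Carnot group of rank four whose velocity is discontinuous at an interior point. This answers the $C^1$ regularity problem in the negative.
\end{abstract}

\section{Introduction}

The regularity of shortest paths is one of the oldest questions of sub-Riemannian geometry \cite[Chapter 10]{Mont}. Normal geodesics solve a Hamiltonian system and are smooth. Strictly abnormal ones satisfy no such system, and most of what is known about them comes from cutting a piece of the curve and then repairing its end-point.

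In this way Leonardi and Monti \cite{LM}, and then Hakavuori and Le Donne \cite{HL} in full generality, excluded corners. Monti, Pigati and Vittone \cite{MPV} found a tangent line at every point. Shortest paths are known to be $C^1$ in rank two and step at most four \cite{BCJPS}, and on analytic three-dimensional manifolds \cite{BFPR}.

In the opposite direction, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{CJ} found a shortest path that is $C^2$ but not $C^3$. Rossi, Schiavoni Piazza and Socionovo \cite{RSS} obtained such a singularity at an interior point, also in Carnot groups. Very recently Cavallucci, Le Donne and Nicolussi Golo \cite{CLN} gave an example that is $C^{1,1/2}$ and no better, and announced examples with arbitrarily small H\"older exponents. All these curves are $C^1$, and both \cite{RSS} and \cite{CLN} list $C^1$ regularity as open.

To our knowledge, the best modulus of continuity available in every structure is that of Lokutsievskiy and Zelikin \cite{LZ}: in step $s$ the velocity is $L_2$-H\"older continuous with exponent $1/(s-1)$. Let $\alpha^*(s)$ be the supremum of the exponents $\alpha<1$ for which this property holds for all constant-speed shortest paths in step at most $s$. Throughout the paper,
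\[
\kappa=2.678\ldots\quad\text{is the root greater than $1$ of}\quad \kappa=1+\ln 2\kappa .
\]

\begin{theorem}\label{thm:face}
As $s\to\infty$, one has $\alpha^*(s)=(1+o(1))\dfrac{\kappa}{2\ln s}$. Moreover, there is a Carnot group containing an arc length parametrized shortest path that is not $C^1$.
\end{theorem}

Quantitative statements are given in Section~\ref{sec:main}. Section~\ref{sec:cor} draws two consequences, on
\begin{itemize}
\item the Fourier coefficients of the velocity;
\item the dimension of the set where a shortest path is not differentiable.
\end{itemize}

Several ideas come from earlier work. The exponent is improved by correcting errors one layer at a time, as in \cite{LM,HL,HL2}. We combine this with Carath\'eodory's theorem, whose use on signatures is familiar from the recombination method of Litterer and Lyons \cite{LL}. The examples rest on the device of Liu and Sussmann \cite{LS}, also central in \cite{CJ,RSS,CLN}: the integral $\int f^2\,dx$ can vanish only if $f\equiv0$ or the curve moves backwards. Hakavuori \cite{Hak} encoded polynomial differential equations in abnormal curves. Constraints involving an area coordinate are used in \cite{CLN}, where repeated primitives of the constraint are announced as the tool behind the smaller exponents. What we add is the alternation of primitives with squarings. It localizes the Liu--Sussmann estimate, so that backward motion in one place cannot pay for a shortcut in another.

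\section{Besov spaces and signatures}

\begin{definition}
For $u\in L_p(0;1)$ put $\omega_p(h,u)=\|u(\cdot+h)-u\|_{L_p(0;1-h)}$. For $0<\alpha<1$, the function $u$ is $L_p$-H\"older continuous with exponent $\alpha$, or $u\in B^\alpha_{p,\infty}$, if
\[
\|u\|_{B^\alpha_{p,\infty}}=\|u\|_p+\sup_{0<h<1}h^{-\alpha}\omega_p(h,u)<\infty .
\]
\end{definition}

\begin{definition}
The signature of level $S$ of a Lipschitz path in $\R^k$ with velocity $u$ is the element
\[
\Sig(u)=1+\sum_{j=1}^S\int_{t_1<\dots<t_j}u(t_1)\otimes\dots\otimes u(t_j)\,dt_1\cdots dt_j
\]
of the tensor algebra truncated at degree $S$.
\end{definition}

We use the following standard facts; see \cite[Chapters 7 and 10]{FV}. The letters $C,c$ denote positive constants that may change from line to line.

\begin{itemize}
\item[(S1)] Signatures multiply under concatenation, and dilating a path by $\lambda$ multiplies the component of degree $j$ by $\lambda^j$. Signatures form the free Carnot group $G_{k,S}=\exp(V_1\oplus\dots\oplus V_S)$. The signatures of the initial arcs of a path form its horizontal lift. The lift is a shortest path if and only if no shorter path has the same signature.

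\item[(S2)] If $Z\in V_j$, $j\ge2$, then $\exp Z$ is the signature of a closed path of length at most $C|Z|^{1/j}$. We call such a path a \emph{loop of degree $j$ and mass $|Z|$}. If $g\in G_{k,S}$ stays in a bounded set and $g-1$ has no components of degree less than $j$, then $g=\exp Z_j\cdots\exp Z_S$ with $Z_i\in V_i$ and $|Z_i|\le C|g-1|$.

\item[(S3)] Let $f_1,\dots,f_k$ be smooth compactly supported vector fields on $\R^N$. If two paths of length at most $\lambda$ have the same signature of level $j$, then the flows of $\dot q=\sum u_if_i(q)$ that they drive differ by at most $C\lambda^{j+1}$.

\item[(S4)] An \emph{integral polynomial} along a path with a given starting point is a function of time built from constants and coordinates by sums, products, and integration from the initial time against coordinates. Its degree counts coordinates and integrations. By the shuffle identity, its final value depends only on the signature of level equal to its degree.
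\end{itemize}

\section{The main results}\label{sec:main}

Let $(M,\Delta,g)$ be a smooth connected sub-Riemannian manifold of constant rank, embedded as a closed submanifold of some $\R^N$. Velocities are regarded as $\R^N$-valued functions, and $l(\gamma)$ is the length of a horizontal curve $\gamma:[0;1]\to M$. As in \cite{LZ}, $\gamma$ is a \emph{$W^1_1$-local minimum} if it is not longer than any horizontal curve that has the same end-points and whose velocity is sufficiently close to $\dot\gamma$ in $L_1$. Put
\[
\tau_j=1+\frac{\ln(j-1)}{\kappa},\qquad \alpha_s=\frac1{2\tau_s}=\frac{\kappa}{2\kappa+2\ln(s-1)} .
\]

\begin{theorem}\label{thm:main}
Let $s\ge3$, let $\Delta$ have step at most $s$ on a compact set $\K\subset M$, and let $2\le p<\infty$.
\begin{itemize}
\item[\cw] Every constant-speed $W^1_1$-local minimum $\gamma$ in $\K$ has $\dot\gamma\in B^{2\alpha_s/p}_{p,\infty}$.
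\item[\cg] There is a constant $C$ such that every constant-speed shortest path $\gamma$ in $\K$ satisfies
\[
\|\dot\gamma\|_{B^{2\alpha_s/p}_{p,\infty}}\le C\,l(\gamma).
\]
\end{itemize}
\end{theorem}

Item \cw{} improves \cite[Theorem 2]{LZ}, which has $1/(s-1)$ in place of $\alpha_s$, for every $s\ge4$. For instance, $\alpha_4>0.35$, $\alpha_{10}>0.27$ and $\alpha_{100}>0.18$. Item \cg{} is an improvement for every $s\ge3$: in \cite{LZ} the exponent is less than $1/(p(s-1))$ and the power of $l(\gamma)$ is less than one.

\begin{theorem}\label{thm:sharp}
For all large $s$, the group $G_{3,s}$ contains a constant-speed shortest path whose velocity belongs to no space $B^\alpha_{p,\infty}$, $p\ge1$, with
\[
\alpha>\frac{\kappa}{2\ln s}\Big(1+C\,\frac{\ln\ln s}{\ln s}\Big).
\]
Here $C$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:notC1}
For some $s$, the group $G_{4,s}$ contains an arc length parametrized shortest path that is differentiable everywhere and whose derivative is discontinuous at an interior point.
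\end{theorem}

These three theorems imply Theorem~\ref{thm:face}. We do not determine $\alpha^*(s)$ for a fixed $s$, nor whether $2\alpha_s/p$ is asymptotically optimal for $p>2$. We also leave open $C^1$ regularity in ranks two and three, and the existence of a shortest path that fails to be differentiable somewhere.

\section{Corollaries of the main theorem}\label{sec:cor}

Let $\gamma$ be as in item \cg{} of Theorem~\ref{thm:main}.

\begin{corollary}[on Fourier coefficients]
The Fourier coefficients $c_m$ of $\dot\gamma$ satisfy $\sum_{|m|\ge n}|c_m|^2\le C\,l(\gamma)^2n^{-2\alpha_s}$ for all $n\ge1$.
\end{corollary}

\begin{proof}
Since $\dot\gamma$ is bounded and $\alpha_s<1/2$, the periodic shift by $h$ changes $\dot\gamma$ by at most $Cl(\gamma)h^{\alpha_s}$ in $L_2$. Parseval's identity with $h=1/(4n)$ bounds the sum over $n\le|m|<2n$. Now add the dyadic blocks.
\end{proof}

\begin{corollary}[on the singular set]
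The times at which $\gamma$ is not differentiable form a set of Hausdorff dimension at most $1-2\alpha_s$.
\end{corollary}

\begin{proof}
Fix $\eta>0$. Call a dyadic interval of length $h$ exceptional if the variance of $\dot\gamma$ over the tripled interval exceeds $h^\eta$. By Theorem~\ref{thm:main} there are at most $Ch^{2\alpha_s-1-\eta}$ of them. Hence the points that lie in infinitely many exceptional intervals form a set of dimension at most $1-2\alpha_s+\eta$. At any other point the means of $\dot\gamma$ over the tripled intervals form a Cauchy sequence, so it is a Lebesgue point.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\textit{Outline of the proof.} We smooth the control at a scale $h$, which saves length, and restore the signature by inserting many small loops. These loops are too long in total. However, many loops of degree $j$ can be replaced by boundedly many, and this creates errors only in degrees $2j$ and higher. We do so for $j=2,\dots,s-1$ and delete the remaining loops. The doubling of the degree is the source of the logarithm.

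\subsection{Reduction to an estimate on the control}

Write $\Delta$ as an orthogonal summand of a trivial Euclidean bundle and project an orthonormal frame to $\Delta$. This gives horizontal fields $f_1,\dots,f_k$ with $|v|_g=\min\{|u|:v=\sum u_if_i\}$. Multiply them by a cutoff with values in $[0;1]$ that equals $1$ near $\K$, and extend them to compactly supported fields on $\R^N$. We may assume $l=l(\gamma)>0$. Then
\[
\dot\gamma=l\sum u_if_i(\gamma),\qquad |u|\equiv1 .
\]
Through the fields $lf_i$, any path in $\R^k$ drives a horizontal curve from $\gamma(0)$ whose length is at most $l$ times that of the path. In case \cg, $l$ is bounded by the diameter of $\K$, and all constants will be independent of $\gamma$. The ball-box theorem \cite{NSW} gives
\begin{equation}\label{eq:bb}
d_{SR}(q,q')\le C|q-q'|^{1/s}\qquad\text{for $q\in\K$ and $q'\in M$ close to $q$.}
\end{equation}

Fix an integer $S\ge s$ with $S(\tau_s-\tau_{s-1})\ge s$. In this section signatures have level $S$. For $h=2^{-n}$, divide $[0;1]$ into \emph{cells} of length $h$. Let $E_j(h)$ be the squared $L_2$-distance from $u$ to the functions that are polynomials of degree at most $j$ on each cell.

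\begin{proposition}\label{prop:main}
There is a constant $C$ such that, for all $0<\delta\le1$,
\[
E_S(h)\le C\eps,\qquad\text{where}\quad \eps=\delta E_0(h)+(h/\delta)^{1/\tau_s}.
\]
In case \cw{} this holds for $h\le h_0(\delta)$.
\end{proposition}

We prove the proposition in the next three subsections, where all constants are independent of $h$ and $\delta$. Since $E_S\le1$, we may assume that $\eps$ is small.

\subsection{Smoothing and restoring the signature}

Let $v$ be the $L_2$-projection of $u$ onto the piecewise polynomials of degree at most $S$. Then $|v|\le C$ and
\begin{equation}\label{eq:gain}
\int_0^1|v|\,dt\le\tfrac12(1+\|v\|_2^2)=1-\tfrac12E_S(h).
\end{equation}
For a cell $I$, let $u_I$ be the mean of $u$ on $I$ and let $e_I=\int_I|u-u_I|^2\le h$. Thus $\sum e_I=E_0(h)$.

Dilate $I$ to unit length, and expand $\Sig(u|_I)$ and $\Sig(v|_I)$ in powers of $u-u_I$ and $v-u_I$. The linear terms are moments of order less than $S$, so they agree. The terms of order two and higher are $O(e_I/h)$, and they occur only in degrees at least two. Apply (S2) and dilate back. We can then append to $v|_I$ one loop of each degree $L=2,\dots,S$, of mass at most $Ce_Ih^{L-1}$, so that the resulting path has the signature of $u|_I$. Its length is at most $Ch$.

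For $2\le j\le s$, let $\sigma_j$ be the power of $2$ in $[\eps^{\tau_s-\tau_j};2\eps^{\tau_s-\tau_j})$. Then $\sigma_2\le\dots\le\sigma_s=1$, and the definition of $\eps$ gives $h\le\delta\eps\sigma_2$. The function $\kappa^{-1}\ln\lambda+2/\lambda$ attains its minimum at $\lambda=2\kappa$, and this minimum equals $1$ by the definition of $\kappa$. Taking $\lambda=(L-1)/(j-1)$, we get $(L-1)(\tau_L-\tau_j)\ge L-2j$. Hence
\begin{equation}\label{eq:scales}
\eps^{2j}\sigma_j^{L-1}\le C\eps^L\sigma_L^{L-1}\qquad(4\le 2j\le L\le s).
\end{equation}

Give a cell $I$ the weight $h+\delta e_I/\eps$. Each weight is at most $2\sigma_2$, and their sum is at most $2$. Group the cells into \emph{$j$-blocks} according to the dyadic interval of length $\sigma_j$ that contains their cumulative weight. There are at most $3/\sigma_j$ such blocks, each of weight at most $3\sigma_j$. For $L\ge j$, an $L$-block is a union of at most $\sigma_L/\sigma_j$ of the $j$-blocks. From $h\le\delta\eps\sigma_2$ we obtain, for $j=2$, the following property.

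\begin{itemize}
\item[$(P_j)$] For $j\le L<s$, the loops of degree $L$ in each $L$-block have total mass at most $C(\eps\sigma_L)^L$. The loops of degree at least $s$ have total mass at most $C\eps^s$. The loops of degree less than $j$ have total length at most $C\eps$.
\end{itemize}

\subsection{Concentrating the loops}

\begin{lemma}\label{lem:conc}
Let $2\le j<s$. Suppose that the path satisfies $(P_j)$ and has length $O(\sigma_j)$ on each $j$-block. By changing only loops, one can make it satisfy $(P_{j+1})$, while on each $j$-block its signature is preserved and its length remains $O(\sigma_j)$.
\end{lemma}

\begin{proof}
Fix a $j$-block and dilate by $1/\sigma_j$. Let $\exp Z_1,\dots,\exp Z_n$ be the signatures of its loops of degree $j$, so that $\sum|Z_i|\le C\eps^j$. The signature of the block has the form
\[
a_0e^{Z_1}a_1\cdots e^{Z_n}a_n=a_0\cdots a_n\;e^{Y_1}\cdots e^{Y_n},\qquad Y_i=(a_i\cdots a_n)^{-1}Z_i\,(a_i\cdots a_n).
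\]
Each $a_i\cdots a_n$ is the signature of a path of bounded length. Hence $|Y_i|\le C|Z_i|$, and $Y_i$ has no components of degree less than $j$.

Apply Carath\'eodory's theorem to the points $Y_i/|Z_i|$ with weights $|Z_i|$. We get numbers $c_i\ge0$, at most $\dim G_{k,S}+1$ of them nonzero, such that
\[
\sum c_iY_i=\sum Y_i,\qquad \sum c_i|Z_i|=\sum|Z_i| .
\]
Replace each $Z_i$ by $c_iZ_i$. The new loops have total length $O(\eps)$. Both $\prod e^{Y_i}$ and $\prod e^{c_iY_i}$ equal $1+\sum Y_i$ up to terms of degree at least $2j$ and size $O(\eps^{2j})$. By (S2), we restore the signature by appending one loop of each degree $L\ge2j$, of mass $O(\eps^{2j})$.

Dilate back. The loops of degree $j$ now have length $O(\eps\sigma_j)$ per block, hence $O(\eps)$ in total. An appended loop of degree $L$ has mass $O(\eps^{2j}\sigma_j^L)$. If $L<s$, the mass added to an $L$-block is $O(\eps^{2j}\sigma_j^{L-1}\sigma_L)$, which is $O((\eps\sigma_L)^L)$ by \eqref{eq:scales}. If $L\ge s$, the total added mass is $O(\eps^{2j}\sigma_j^{s-1})$. This is $O(\eps^s)$, by \eqref{eq:scales} when $2j\le s$ and trivially otherwise.
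\end{proof}

\subsection{Repairing the end-point}

Apply Lemma~\ref{lem:conc} for $j=2,\dots,s-1$. On every $(s-1)$-block the resulting path has the signature of $u$ and length $O(\sigma_{s-1})$. Flows driven by paths of bounded length are uniformly Lipschitz. So, by (S3) and the choice of $S$, the driven curve ends within
\[
C(l\sigma_{s-1})^{S+1}/\sigma_{s-1}\le C(l\eps)^s
\]
of $\gamma(1)$.

Now delete all loops of degree $L\ge s$. By (S3) with level $L-1$, deleting such a loop of mass $|Z|$ moves the end-point by at most $Cl^L|Z|\le Cl^s|Z|$. By $(P_s)$ the total displacement is at most $C(l\eps)^s$. Using \eqref{eq:bb}, join the end-point to $\gamma(1)$ by a curve of length $O(l\eps)$. By \eqref{eq:gain} and $(P_s)$ we have obtained a horizontal curve from $\gamma(0)$ to $\gamma(1)$ of length at most
\[
l\big(1-\tfrac12E_S(h)+C\eps\big).
\]
This proves Proposition~\ref{prop:main} in case \cg.

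The control of this curve is $v$, interrupted by pieces of total length $O(\eps)$. Run these pieces at unit speed and rescale time linearly to $[0;1]$. If $\delta$ is fixed and $h\to0$, then $\eps\to0$, $v\to u$ in $L_2$, and times are displaced by $O(\eps)$. Approximating $u$ by continuous functions, we see that the new control tends to $u$ in $L_1$. Therefore the new velocity tends to $\dot\gamma$ in $L_1$, which proves case \cw.

\subsection{Passing to Besov spaces}

Let $K$ be a power of $2$. On a cell $I$, the polynomial $v-u_I$ has $L_2$-norm at most $e_I^{1/2}$. Hence it is within $CK^{-1}e_I^{1/2}$ of a step function with step $h/K$. Proposition~\ref{prop:main} with $\delta=K^{-2}$ gives
\[
E_0(h/K)\le2E_S(h)+CK^{-2}E_0(h)\le CK^{-2}E_0(h)+C_Kh^{2\alpha_s}.
\]
Fix $K$ with $CK^{-2}\le1/(2K)$. Since $2\alpha_s<1$, iteration yields $E_0(h)\le Ch^{2\alpha_s}$.

Let $u^n$ be the step function of the means of $u$ at scale $2^{-n}$. Then $\|u^{n+1}-u^n\|_2\le C2^{-n\alpha_s}$, and so
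\[
\omega_2(h,u)\le C\sum_{n\ge0}2^{-n\alpha_s}\min\{1,2^nh\}^{1/2}\le Ch^{\alpha_s}.
\]
Finally, $\omega_p(h,u)^p\le2^{p-2}\omega_2(h,u)^2$ and $\omega_p(h,\dot\gamma)\le Cl\,(\omega_p(h,u)+h)$. Theorem~\ref{thm:main} is proved.\qed

\section{Localizing the Liu--Sussmann estimate}\label{sec:tools}

This section contains the tools common to both examples.

\subsection{Competitors}

Both examples are lifts of graphs $\Gamma_0(x)=(x,\Phi(x))\in\R^{1+d}$, where $X_-\le x\le3X$. Here $X>0$ is small, $X_-$ is $0$ or $-X$, and $|\Phi'|\le1/10$. Let $L(x)$ be the arc length function of $\Gamma_0$.

Suppose that the lift to $G_{1+d,s}$ of the part $x\le X/2$ is not a shortest path. Take a shorter path with the same starting point and signature, append the rest of $\Gamma_0$, and parametrize by arc length. We call the result $\Gamma=(x,Y):[0;T_*]\to\R^{1+d}$ the \emph{competitor}. A \emph{constraint} is an integral polynomial that vanishes identically along $\Gamma_0$. By (S4), a constraint of degree at most $s$, evaluated along $\Gamma$, vanishes at $T_*$.

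Let $B=\{t:\dot x(t)<1/2\}$, $\beta(I)=|B\cap I|$ and $\beta=|B|$. Since $\frac12-\frac32\one_B\le\dot x\le1-\frac12\one_B$, for a function $F\ge0$ and a time interval $I$ we have
\begin{equation}\label{eq:basic}
\int F\,dt\le2\int F\,dx+3\int_BF\,dt,\qquad |I|\ge\int_Idx+\tfrac12\beta(I).
\end{equation}
In particular $\beta\le X/10$. The coordinate $x$ decreases only on $B$, and by at most $\beta$ in total.

Let $T(x')$ be the first time at which $x=x'$. For $I=[t_1;t_2]$ define the additive \emph{surplus}
\[
\E(I)=|I|-L(x(t_2))+L(x(t_1)).
\]
The time $T(X)$ lies on the appended arc. Hence $B\subset[0;T(X)]$ and $\E([0;T(X)])<0$. In each example we shall contradict this inequality.

For a unit vector $\Theta$ with first component at least $0.99$,
\begin{equation}\label{eq:cal}
1=\langle\Theta,\dot\Gamma\rangle+\tfrac12|\dot\Gamma-\Theta|^2\ge\langle\Theta,\dot\Gamma\rangle+\tfrac1{10}\one_B .
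\end{equation}
Suppose that $\Phi$ is $C^2$ on $x(I)$, and let $\Theta(x)=(\Theta_0,\Theta_\perp)$ be the unit tangent of $\Gamma_0$. Integrating \eqref{eq:cal}, and then integrating by parts, we get
\begin{equation}\label{eq:surplus}
\E(I)=\frac12\int_I|\dot\Gamma-\Theta(x)|^2dt+\big[\langle\Theta_\perp,Y-\Phi(x)\rangle\big]_{t_1}^{t_2}-\int_I\langle\Theta_\perp',Y-\Phi(x)\rangle\,dx .
\end{equation}

A \emph{window} is a set $W(x_0,\sigma)=\{t:|x(t)-x_0|\le\sigma\}$ with $[x_0-\sigma;x_0+\sigma]\subset(0;3X)$. Note that $\int_W|dx|\le2\sigma+2\beta(W)$. If $\beta(W(x_0,3\sigma))<\sigma$, then any two times in $W(x_0,2\sigma)$ are joined by an interval that lies in $W(x_0,3\sigma)$ and has length at most $11\sigma$. Indeed, leaving the larger window and returning requires a backward motion of length $\sigma$ inside it.

We write $\psi=\psi_0((x-x_0)/\sigma)$, where $0\le\psi_0\le1$ is a fixed smooth function that equals $1$ on $[-1;1]$ and is supported in $(-2;2)$.

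\subsection{Chains}

A \emph{chain} is a finite sequence of functions $w_0,w_1,\dots$ that vanish at $t=0$ and satisfy
\[
|\dot w_0|\le1,\qquad dw_{i+1}=w_i^{e_i}\,dx,\qquad e_i\in\{1,2\}.
\]
A step is \emph{linear} if $e_i=1$ and \emph{quadratic} if $e_i=2$. Define weights by $d_0=1$ and $d_{i+1}=e_id_i+1$, and put $N_i=\max_{j\le i}|w_j|^{1/d_j}$. By induction, $N_i(t)\le t$. If $w_0$ is a constraint, so is every $w_i$.

Suppose that $w_j$ is followed by $k$ linear steps, that $\varphi$ is a fixed integer power of $\psi$, and that $W=W(x_0,2\sigma)$ has $\beta(W)\le\sigma$. Repeated integration by parts gives
\begin{equation}\label{eq:weak}
\Big|\int\varphi\,dw_j\Big|=\Big|\int\varphi^{(k+1)}w_{j+k}\,dx\Big|\le C\sigma^{-k}\sup_W|w_{j+k}| .
\end{equation}

\begin{lemma}\label{lem:chain}
Let $e_n=2$ and $m=d_{n+1}=2d_n+1$. The following holds with constants depending only on the sequence $(e_i)$.
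\begin{itemize}
\item[(a)] If $w_{n+1}(T_*)=0$, then $N_n\le C\beta$ everywhere.
\item[(b)] Let $w_{n+1}$ be followed by $k\ge\theta m$ linear steps, where $0<\theta\le2$. If $N_{n+1+k}\le\nu\le\sigma$ on $W=W(x_0,2\sigma)$, then
\[
N_n\le C\beta(W)+C\nu(\nu/\sigma)^\theta\quad\text{on }W(x_0,\sigma).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $t_0$ with $\nu_0=N_n(t_0)>0$, and let $I=[t_0-\nu_0;t_0]$. We claim that
\begin{equation}\label{eq:dich}
\beta(I)\ge c\nu_0\qquad\text{or}\qquad\int_Iw_n^2\,dt\ge c\nu_0^m .
\end{equation}
Dividing $t$ and $x$ by $\nu_0$, and $w_i$ by $\nu_0^{d_i}$, we may assume $\nu_0=1$. Then $w_0,\dots,w_n$ are bounded and Lipschitz on $I$, with uniform constants. Suppose that $|w_i|\ge a$ somewhere on $I$, where $0<a\le1$. Then $w_i$ keeps its sign and satisfies $|w_i|\ge a/2$ on a subinterval of length $ca$. If $\beta(I)$ is small in terms of $a$, the integral of $w_i^{e_i}dx$ over this subinterval has modulus at least $ca^3$. So $|w_{i+1}|\ge ca^3$ somewhere on $I$. Starting from an index with $|w_i(t_0)|=1$ and proceeding up to $n$, we obtain \eqref{eq:dich}.

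(a) Let $t_0$ maximize $N_n$. By \eqref{eq:basic}, $\int w_n^2\,dt\le3\beta\nu_0^{m-1}$. Either alternative in \eqref{eq:dich} now gives $\nu_0\le C\beta$.

(b) We may assume $\beta(W)\le\sigma$. Let $t_0$ maximize $\psi^2N_n$, and let $A$ be the maximum. It suffices to bound $A$. Let $C_1/\sigma$ be the Lipschitz constant of $\psi$. If $\psi(x(t_0))\le2C_1\nu/\sigma$, then $A\le C\nu(\nu/\sigma)^2$, as required. Otherwise $\psi\ge\psi(x(t_0))/2$ on $I$, and $I\subset W$. The first alternative in \eqref{eq:dich} gives $A\le C\beta(W)$. The second, together with \eqref{eq:basic} and \eqref{eq:weak}, gives
\[
cA^m\le\int\psi^{2m}w_n^2\,dt\le C\sigma^{-k}\nu^{m+k}+3\beta(W)A^{m-1}.
\]
Hence $A\le C\beta(W)+C\nu(\nu/\sigma)^{k/m}$.
\end{proof}

\subsection{From integral to pointwise bounds}

\begin{lemma}\label{lem:point}
There are absolute constants $c,C$ with the following property. Let $0<\ell\le\sigma$ and $W=W(x_0,3\sigma)$. Let $f$ be a vector-valued Lipschitz function of time such that
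\[
|\dot f|\le\frac{1+|f|}{\ell}\ \text{ on }W,\qquad \beta(W)\le D\le c\ell,\qquad \int\psi^2|f|^2dx\le\frac{D^3}{\ell^2}.
\]
Assume also that one of the following holds on $W$: \textup{(i)} $|f|\le\sigma/\ell$; \textup{(ii)} $|\dot f|\le1/\ell$; \textup{(iii)} $\sigma=\ell$. Then $|f|\le CD/\ell$ on $W(x_0,\sigma)$.
\end{lemma}

\begin{proof}
Let $A=\max|\psi f|$. Each of the three conditions gives $|f|\le C(A+\sigma/\ell)$ on $W(x_0,2\sigma)$; in case (iii) use Gr\"onwall's inequality. So $\psi f$ is Lipschitz in $t$ with constant $C(1+A)/\ell$. It vanishes at $t=0$. Integrating near its maximum and using \eqref{eq:basic}, we get
\[
\frac{c\,\ell A^3}{1+A}\le\int|\psi f|^2dt\le\frac{2D^3}{\ell^2}+3DA^2 .
\]
If $D/\ell$ is small, this forces first $A\le1$ and then $A\le CD/\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

\textit{Outline of the proof.} The example is a thin helix that winds faster and faster near the origin. It is too oscillatory for one application of the Liu--Sussmann estimate. We use Lemma~\ref{lem:chain}(b) $J$ times to descend to the scale of its radius, and compare lengths there.

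\subsection{The curve and the chain}

Fix an integer $J\ge3$ and put
\[
\theta=\kappa-1,\qquad n=J^2,\qquad r=\Big\lfloor\frac{J\kappa}{2\theta}\Big\rfloor+1,\qquad q=n-1-r,\qquad \eta=2r-\frac{J\kappa}{\theta}\in(0;2].
\]
Take $X_-=0$, $Y=y\in\C$, and
\[
\Phi(x)=x^n\exp(\I x^{-q}),\qquad\text{so that}\qquad\Phi'=(nx^{n-1}-\I qx^r)\exp(\I x^{-q}).
\]
Until Section~\ref{subsec:count}, constants may depend on $J$, and $X$ is small in terms of $J$.

Let $a=\im\int\bar y\,dy$ and $a_0(x)=-qx^{2n-q}/(2n-q)$. Both components of
\[
f=\big(|y|^2-x^{2n},\ a-a_0(x)\big)
\]
are constraints. Start a chain with $w_0=c\int|f|^2dx$, followed by $4J+3$ linear steps, and call this stage $0$. For $j=1,\dots,J$, stage $j$ consists of one quadratic step, which produces some weight $m_j$, followed by $\lceil\theta m_j\rceil$ linear steps. End the chain with one more quadratic step, of weight $m_{J+1}$. Let $s$ be at least the degree of the last function. Denote by $\N_j$ the function $N_i$ for the last index $i$ of stage $j$. By Lemma~\ref{lem:chain}(a), $\N_J\le C\beta$.

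\subsection{Descent through the scales}

For $0<x_0\le X$ and $0\le j\le J$, put $\sigma_j=x_0^{J(J-j)}$ and $\lambda=x_0^{J\kappa/\theta}$. For $j<J$ let
\[
\nu_j=\sup_{W(x_0,\sigma_j)}\N_j,\qquad\beta_j=\beta(W(x_0,2\sigma_j)),
\]
and let $\nu_J=\sup\N_J$. Put $\mu_j=\min\{\nu_j/\sigma_j,\lambda\}$. We claim that
\begin{equation}\label{eq:descent}
\mu_j\le C(\beta_j/\sigma_j+\mu_{j+1})\qquad(0\le j<J).
\end{equation}
This is trivial if $\mu_{j+1}=\lambda$. Otherwise $\nu_{j+1}/\sigma_j=\mu_{j+1}x_0^{-J}\le1$, and Lemma~\ref{lem:chain}(b) gives
\[
\nu_j/\sigma_j\le C\beta_j/\sigma_j+C(\mu_{j+1}x_0^{-J})^{\kappa}.
\]
The last term is at most $C\mu_{j+1}\lambda^\theta x_0^{-J\kappa}=C\mu_{j+1}$, which proves \eqref{eq:descent}.

By Fubini's theorem, $\int_0^X(\beta_j/\sigma_j)\,dx_0\le C\beta$. Put $\rho=\sigma_0=x_0^n$ and $D=\nu_0+\beta_0$. Iterating \eqref{eq:descent}, we obtain
\begin{equation}\label{eq:total}
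\int_0^X\min\{D/\rho,\lambda\}\,dx_0\le C\beta .
\end{equation}

\subsection{Comparison of lengths}

Suppose that $D\le\lambda\rho$ at $x_0$. On $W(x_0,\rho)$ we have $|\dot f|\le C(|y|+\rho)\le C(|f|^{1/2}+\rho)$. Thus $F=f/\rho^2$ satisfies $|\dot F|\le(1+|F|)/\ell$ with $\ell=c\rho\le\rho/3$. Take $\sigma=\ell$. By \eqref{eq:weak} and $\lambda\le x_0^J$,
\[
\int\psi^2|F|^2dx\le C\rho^{-4}\rho^{-4J-3}D^{4J+4}\le CD^3\rho^{-6}\lambda^{4J+1}\le D^3/\ell^2 .
\]
Lemma~\ref{lem:point}(iii) now gives
\begin{equation}\label{eq:helix}
\big||y|-x^n\big|\le CD,\qquad|a-a_0(x)|\le C\rho D\qquad\text{on }W(x_0,\ell).
\end{equation}

Choose $X=x_1>x_2>\cdots$ with $x_{i+1}=x_i-c'x_i^n$. Here $c'$ is so small that $x_i-x_{i+1}\le\ell/2$ for every $x_0\in[x_{i+1};x_i]$. Let $I_i=[T(x_{i+1});T(x_i)]$. We claim that, for every such $x_0$,
\begin{equation}\label{eq:cell}
\E(I_i)\ge\tfrac1{10}\beta(I_i)-CX^\eta\rho\min\{D/\rho,\lambda\}.
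\end{equation}

If $D>\lambda\rho$, this follows from the second inequality in \eqref{eq:basic}, because $L'-1\le Cx^{2r}$ and $x_0^{2r}=x_0^\eta\lambda$.

Let $D\le\lambda\rho$. Then $I_i\subset W(x_0,\ell)$ and $|I_i|\le C\rho$. Write $\varrho=|y|$; by \eqref{eq:helix} it is comparable to $\rho$. In the orthonormal coframe $(dx,d\varrho,da/\varrho)$ take
\[
\Theta=(\Theta_0,\Theta_1,\Theta_2)=(1,\,nx^{n-1},\,-qx^r)/L'(x).
\]
By \eqref{eq:cal},
\[
|I_i|\ge\tfrac1{10}\beta(I_i)+\int_{I_i}\big(\Theta_0\,dx+\Theta_1\,d\varrho+\Theta_2\,da/\varrho\big).
\]
Since $|\dot a|\le\varrho$, replacing $da/\varrho$ by $da/x^n$ changes the integral by $O(x_0^rD)$. After this replacement the integral equals
\[
\int L'(x)\,dx+\int\Theta_1\,d(\varrho-x^n)+\int\Theta_2x^{-n}\,d(a-a_0).
\]
The functions $\Theta_1$ and $\rho\,\Theta_2x^{-n}$ are $O(x_0^r)$, with $x$-derivatives $O(x_0^{r-1})$. By \eqref{eq:helix} and integration by parts, the last two integrals are $O(x_0^rD)$. As $r\ge\eta$, this proves \eqref{eq:cell}.

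Average \eqref{eq:cell} over $x_0\in[x_{i+1};x_i]$, sum over $i$, and use \eqref{eq:total}. On the remaining interval $[0;\lim T(x_i)]$ the surplus equals the length. Hence
\[
\E([0;T(X)])\ge\big(\tfrac1{10}-CX^\eta\big)\beta\ge0 .
\]
This contradiction shows that the part $x\le X/2$ of the helix lifts to a shortest path.

\subsection{The step and the exponent}\label{subsec:count}

We have $m_1=8J+9$ and $m_{j+1}\le2\kappa m_j+3$. A function of weight $d$ in the chain has degree at most $(4n+1)d$. So any step $s\ge C_0J^3(2\kappa)^J$ suffices, where $C_0$ is absolute. Given a large $s$, take the largest such $J$. Since $\ln2\kappa=\theta$, we get $\theta J=\ln s-O(\ln\ln s)$.

Let $u$ be the unit tangent of the helix as a function of arc length. Let $x_0$ be small and $h=x_0^{q+1}/q$. For $x\in[x_0;2^{1/(q+1)}x_0]$, a time shift by $h$ changes the phase $x^{-q}$ by an amount between $1/3$ and $1$. Hence $|u(\cdot+h)-u|\ge cx_0^r$ there, and $\omega_1(h,u)\ge ch^{(r+1)/(q+1)}$. So the velocity does not belong to $B^\alpha_{1,\infty}\supset B^\alpha_{p,\infty}$ when $\alpha$ exceeds
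\[
\frac{r+1}{q+1}=\frac{\kappa}{2\theta J}\big(1+O(1/J)\big)=\frac{\kappa}{2\ln s}\Big(1+O\Big(\frac{\ln\ln s}{\ln s}\Big)\Big).
\]
Theorem~\ref{thm:sharp} is proved.\qed

\section{Proof of Theorem~\ref{thm:notC1}}

\textit{Outline of the proof.} One coordinate $y$ makes infinitely many tiny kinks, all of slope $\pm\eps$. Their positions are dictated by a slowly oscillating coordinate $\xi$. Kinks of width less than $\beta$ carry too little length to matter. Near each larger kink, an algebraic constraint keeps the competitor close to the curve, except possibly in a short core. In the core a differential constraint and a translation-invariant calibration take over.

\subsection{The curve and its constraints}

Let $\chi(U)=2U/(1+\sqrt{1+4U^2})$. This is the root in $(-1;1)$ of $U(1-\chi^2)=\chi$, and $(1+\chi^2)\chi'=(1-\chi^2)^2$. For $\mu>0$ put
\[
V(\Xi,\mu)=\frac{\chi}{1+\Xi\chi},\qquad\text{where }\chi=\chi(\Xi/\mu).
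\]
Take $X_-=-X$, $Y=(y,\xi)\in\R\times\C$, and $\Phi=(\phi,\xi_0)$. We set $\Phi=0$ for $x\le0$, and for $x>0$
\[
\phi(x)=\eps x^{20}\,V(\sin\ln x,\,x^{19}),\qquad\xi_0(x)=(4+\I)x^{3+\I}.
\]
Put $a_k=e^{-k\pi}$ and $x_k=e^{\pi/2}a_k$. We shall fix an absolute constant $K$, then a small $\eps$, and finally a small $X=x_{k_1}$.

Let $\lambda(x)=x(|\sin\ln x|+x^{19})$. On $[x_{k+1}/2;2x_k]$ it is comparable to $|x-a_k|+a_k^{20}$. From $|\chi'|\le C(1+|U|)^{-2}$ and $|\chi''|\le C(1+|U|)^{-3}$ we get
\[
|\phi'|\le C\eps(x^{40}\lambda^{-2}+x^{19}),\qquad|\phi''|\le C\eps(x^{40}\lambda^{-3}+x^{18}).
\]
Therefore, on $[x_{k+1}/2;2x_k]$,
\begin{equation}\label{eq:phi}
|\phi'|\le C\eps,\quad|\phi''|\le C\eps a_k^{-20},\quad\int|\phi''|\,dx\le C\eps,\quad\int\phi'^2dx\le C\eps^2a_k^{20}.
\end{equation}
In particular $L(x)-L(0)=x+O(x^5)$ for $x>0$, so the arc length parametrization of $\Gamma_0$ and its lift are differentiable everywhere. But $\phi'(a_k)=(-1)^k\eps$, so their derivatives are discontinuous at $x=0$. It remains to prove minimality.

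Along any path define
\[
p=\int\xi\,dx,\quad\Xi=\frac{\im p}{x^4},\quad\mu=x^{19},\quad U=\frac\Xi\mu,\quad v=\frac{y}{\eps x^{20}},\quad m=1-\Xi v,
\]
\[
P=\Xi(m^2-v^2)-\mu vm,\qquad\Omega=(m^2+v^2)(dv+v^2d\Xi)-(m^2-v^2)^2dU .
\]
Along $\Gamma_0$, for $x>0$, we have $p=x^{4+\I}$, $\Xi=\sin\ln x$ and $v/m=\chi(U)$. So $P$ and $\Omega$ vanish there, by the two equations for $\chi$. They also vanish along $\Gamma_0$ for $x<0$. Choose an integer $N$ that clears the denominators. Then the real and imaginary parts of $f_1$, and the functions $f_2,f_3,f_4$, are constraints, where
\[
f_1=x\xi-(4+\I)p,\qquad f_2=x^NP,\qquad f_3=\int x^N\Omega,\qquad f_4=\int f_3^2\,dx .
\]
With $\chi=\chi(U)$ and $V=V(\Xi,\mu)$, the polynomial $P$ factors as
\begin{equation}\label{eq:factor}
P=-\frac{\mu+\sqrt{\mu^2+4\Xi^2}}2\,(1+\Xi\chi)\,\widehat P,\qquad\widehat P=(v-V)\big(1+(\chi-\Xi)v\big).
\end{equation}
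The unwanted root of $\widehat P$ is very large when $|\Xi|=1$. This will prevent the competitor from skipping a kink.

\subsection{Global estimates}

Fix a number $b$ with $\beta<b<1$; at the end we let $b\to\beta$. Lemma~\ref{lem:chain}(a) with $n=0$, together with \eqref{eq:basic}, gives $|f_1|\le Cb$ and $\int|f_1|^2dt\le Cb^3$. For $x>0$ we have $d(px^{-4-\I})=f_1x^{-5-\I}dx$, and $px^{-4-\I}=1$ at time $T_*$. If $x(t)\ge3b$, then $x(t')\ge(x(t)+t'-t)/2$ for $t'\ge t$. Integrating from $t$ to $T_*$, we obtain
\begin{equation}\label{eq:slow}
|px^{-4-\I}-1|\le C\min\{bx^{-4},\,b^{3/2}x^{-5}\},\qquad|\xi-\xi_0(x)|\le Cb/x .
\end{equation}
The last inequality is trivially true for $0<x<3b$ as well.

For $f\in\{f_2,f_3,f_4\}$, consider the chain that starts with $c\int f^2dx$ and has $j=8N+200$ linear steps followed by a quadratic one. Let $s$ be at least the degrees of all functions in these chains. By Lemma~\ref{lem:chain}(a) and \eqref{eq:weak}, we have $\int\psi^2f^2dx\le C_\eps b^{j+1}\sigma^{-j}$ whenever $\sigma\ge b$. All windows used below satisfy $\sigma\ge cx_0^{20}$ and $\sigma\ge cbx_0^{-1/2}$. Hence, for small $X$,
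\begin{equation}\label{eq:tiny}
\int\psi^2f^2dx\le b^3x_0^{4N+50},\qquad f\in\{f_2,f_3,f_4\}.
\end{equation}

\subsection{Discarding the small kinks}

Let $k_0\ge k_1$ be the first index $k$ such that
\begin{equation}\label{eq:stop}
x_k^{20}\le b\qquad\text{or}\qquad\int_0^{T(x_k)}(\dot y^2+\one_B)\,dt\ge K\eps^2x_k^{20}.
\end{equation}
On $I_*=[0;T(x_{k_0})]$ apply \eqref{eq:surplus} to the $C^2$ graph of $(0,\xi_0)$. Its tangent has no $y$-component, is constant for $x\le0$, and satisfies $|\Theta_\perp|\le Cx^2$ and $|\Theta_\perp'|\le C|x|$. By \eqref{eq:phi}, over $x\le x_{k_0}$ this graph is shorter than $\Gamma_0$ by at most $C_0\eps^2x_{k_0}^{20}$, with $C_0$ absolute. Using \eqref{eq:slow}, we get
\[
\E(I_*)\ge\int_{I_*}\big(\tfrac12\dot y^2+\tfrac1{10}\one_B\big)dt-CXb-C_0\eps^2x_{k_0}^{20}.
\]
Fix $K=20C_0$. Either alternative in \eqref{eq:stop} then gives
\begin{equation}\label{eq:initial}
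\E(I_*)\ge\tfrac1{20}\beta(I_*)-C(X+\eps^2)b .
\end{equation}

Now let $k_1\le k<k_0$. Put
\[
I_k=[T(x_{k+1});T(x_k)],\quad a=a_k,\quad r=a^{20},\quad\beta_k=\beta\big(\{x_{k+1}/2\le x\le2x_k\}\big),\quad D=\beta_k+a^{1/2}b .
\]
If $k>k_1$, all times with $x\le2x_k$ precede $T(x_{k-1})$. If $k=k_1$, those after $T(x_k)$ lie on the appended arc. Since \eqref{eq:stop} fails for the indices less than $k_0$, in both cases
\begin{equation}\label{eq:apriori}
b\le Cr,\qquad\int_{\{x\le2x_k\}}\dot y^2dt\le C\eps^2r,\qquad D\le C\eps^2r .
\end{equation}
By \eqref{eq:slow}, for $x_{k+1}/2\le x\le2x_k$ we also have
\begin{equation}\label{eq:Xi}
|\Xi-\sin\ln x|\le Ca^5b\le\mu/2,\qquad\dot\Xi=\big(\cos\ln x+O(a^{16})\big)\dot x/x .
\end{equation}
In the next two subsections we prove
\begin{equation}\label{eq:period}
\E(I_k)\ge\tfrac1{10}\beta(I_k)-C\eps D-Ca^{1/2}b .
\end{equation}

\subsection{Away from the core}

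Put $R=r/a$. If $r\ge ba^{-1/2}$, there is no core, and we call all times of $I_k$ \emph{regular}. If $r<ba^{-1/2}$, the \emph{core} is $[T(a-R);T(a+R)]$, and the regular times are those in $I_k$ with $|x-a|\ge R/4$. In both cases $\lambda(x)\ge cba^{-1/2}$ at regular times.

\begin{lemma}\label{lem:pin}
We have $|v|\le2$ and $|y-\phi(x)|\le CD$ at all times of $I_k$ if there is no core, and at all times of $I_k$ with $|x-a|\ge R/2$ otherwise.
\end{lemma}

\begin{proof}
Let $t$ be regular and $x_0=x(t)$. We first show that, for any fixed $C_1$,
\begin{equation}\label{eq:implication}
v(t)^2\le C_1\lambda(x_0)/r\quad\Longrightarrow\quad|\widehat P(t)|\le CD/(\eps r)\le C\eps .
\end{equation}
Take $\sigma=c\lambda(x_0)$, with $c$ so small that $\lambda$ and $x$ vary by at most a factor $2$ on $W=W(x_0,3\sigma)$. Since $b\le\sigma$, all times in $W$ are within $C\sigma$ of $t$. By \eqref{eq:apriori} and the Cauchy--Schwarz inequality, $v^2\le C\sigma/r$ on $W$.

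Put $f=f_2x_0^{1-N}/\lambda(x_0)$. By \eqref{eq:factor} and \eqref{eq:Xi}, $|f|$ is comparable to $|\widehat P|$ on $W$. As $\widehat P$ is quadratic in $v$ with bounded coefficients, $|\partial_v\widehat P|\le C(1+|\widehat P|^{1/2})$. Moreover,
\[
|\dot v|\le\frac C{\eps r},\qquad|\partial_\Xi P|+|\partial_\mu P|\le C(1+v^2)\le\frac{C\sigma}r,\qquad|\dot\Xi|+|\dot\mu|\le\frac C{x_0}.
\]
Hence $|\dot f|\le(1+|f|)/\ell$ and $|f|\le C\sigma/r\le\sigma/\ell$, where $\ell=c\eps r$. For small $\eps$, the remaining hypotheses of Lemma~\ref{lem:point}(i) follow from \eqref{eq:apriori} and \eqref{eq:tiny}. This proves \eqref{eq:implication}.

By induction on $k$, we may assume that $|v|\le2$ at time $T(x_k)$. For $k=k_1$ this holds because $T(X)$ lies on the appended arc. By \eqref{eq:apriori}, $v^2\le Ca/r$ throughout $I_k$. At the two ends of $I_k$ we have $|\sin\ln x|=1$, so \eqref{eq:implication} applies. There $|\chi-\Xi|\le C\mu$, and $|(\chi-\Xi)v|\le C\mu^{1/2}$. The second factor of $\widehat P$ is thus at least $1/2$, and $|v-V|\le C\eps$ at both ends. In particular the induction continues.

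Suppose that $|v-V|\le1/10$ at a regular time. Then $|v|\le2$, so \eqref{eq:implication} applies. The second factor of $\widehat P$ is at least $1/3$, since at $v=V$ it equals $(1+\chi^2)/(1+\Xi\chi)$. Hence
\[
|v-V|\le CD/(\eps r)\le C\eps<1/20 .
\]
By continuity, this bound holds on every interval of regular times that contains an end of $I_k$. These intervals cover all times in the statement, because $x$ decreases by at most $b\le CaR$. Finally, $|\partial_\Xi V|\le C/\mu$ and \eqref{eq:Xi} give $|\eps x^{20}V-\phi(x)|\le Ca^6b\le D$.
\end{proof}

Let $I$ be $I_k$ if there is no core, and one of the two parts of $I_k$ outside the core otherwise. Denote by $\Theta_y,\Theta_\xi$ the components of the unit tangent of $\Gamma_0$. By \eqref{eq:phi} and $b\le Cr$,
\[
\sup_I|\Theta_y|+\int_I|\Theta_y'|\,|dx|\le C\eps,\qquad\sup_I|\Theta_\xi|+\int_I|\Theta_\xi'|\,|dx|\le Ca^2 .
\]
So \eqref{eq:surplus}, \eqref{eq:slow} and Lemma~\ref{lem:pin} give
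\[
\E(I)\ge\tfrac1{10}\beta(I)-C\eps D-Cab .
\]
This proves \eqref{eq:period} when there is no core.

\subsection{The core}

Let $I$ be the core. We now measure time, $x$, $\beta$ and $\E$ in units of $r$. Put
\[
\delta=\frac Dr,\quad\zeta=\frac{(-1)^ky}{\eps r},\quad Q=\frac{(-1)^kf_3}{a^N},\quad z=\frac{f_4}{a^{2N}r},\quad\Pi(\zeta)=(1-\zeta^2)^2 .
\]
Then $dz=Q^2dx$ and $|\dot\zeta|\le1/\eps$. By \eqref{eq:apriori} and the definition of the core,
\[
a\le\delta\le C\eps^2,\qquad\beta(I)\le\delta,\qquad|I|\le C/a,\qquad\int_I\dot\zeta^2dt\le C .
\]

On the window $W(a,2R)$, taken in the original units, Lemma~\ref{lem:pin} and the Cauchy--Schwarz inequality give $\zeta^2\le C/a$. There $x/a-1$ and $\Xi$ are $O(a^{18})$. By \eqref{eq:Xi}, in the new units $\dot U=((-1)^k+O(a^{16}))\dot x$. Substituting into $\Omega$, we find
\begin{equation}\label{eq:ode}
dQ=(1+\zeta^2)\,d\zeta-\Pi\,dx+e\,dt,\qquad|e|\le Ca^{16}(1+\zeta^4)/\eps\le a^2 .
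\end{equation}

\emph{The ends of the core.} On the windows $W(a\pm R,R/2)$ we have $|v|\le2$, so $|\dot Q|\le C/\eps$. Lemma~\ref{lem:point}(ii) with $\ell=c\eps r$, together with \eqref{eq:tiny}, gives $|Q|\le C\delta/\eps$ on $W(a\pm R,R/6)$. On these smaller windows $|\dot z|\le C\delta^2/\eps^2$. Apply the same lemma to $c\eps^2z/\delta^2$ with $\ell=r$; here \eqref{eq:tiny} suffices because $\delta\ge a$. Also $\phi(a\pm R)=(-1)^k\eps r(\pm1+O(a))$. Thus, at the times $T(a\pm R)$,
\begin{equation}\label{eq:ends}
|\zeta\mp1|\le C\delta/\eps,\qquad|Q|\le C\delta/\eps,\qquad|z|\le C\delta^3/\eps^2 .
\end{equation}

\emph{A bound for $\zeta$.} Let $A=\max_I|\zeta|$. By \eqref{eq:ode} and \eqref{eq:ends}, $\int_I\Pi\,dx\le C$. So $\int_I\Pi\,dt\le C(1+A^4)$ by \eqref{eq:basic}. The derivative of $\zeta^3/3-\zeta$ has modulus $\Pi^{1/2}|\dot\zeta|$. Hence $A^3/3-A\le C(1+A^2)$, that is, $A\le C$.

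\emph{A bound for $Q$.} Now $|\dot Q|\le C/\eps$ on $I$. Let $A'=\max_I|Q|$. If $A'$ is more than twice the values of $|Q|$ at the ends, then $\int_IQ^2dt\ge c\eps A'^3$. In any case \eqref{eq:basic} and \eqref{eq:ends} give $\int_IQ^2dt\le C\delta^3/\eps^2+3\delta A'^2$. It follows that $A'\le C\delta/\eps$, and
\begin{equation}\label{eq:Q}
\int_IQ^2dt\le C\delta^3/\eps^2\le C\delta^2 .
\end{equation}

\emph{The calibration.} Define functions of $\zeta$ by
\[
\Sigma=\frac{\eps\Pi}{1+\zeta^2},\qquad F=\frac1{\sqrt{1+\Sigma^2}},\qquad H=\frac{1-F}{\Pi},\qquad G=\eps\Sigma F-(1+\zeta^2)H .
\]
They are smooth, and $G,H,H'$ are $O(\eps^2)$ for $|\zeta|\le A$. Apply \eqref{eq:cal} with $\Theta=(F,(-1)^k\Sigma F,0)$, and then use \eqref{eq:ode} to eliminate $\Pi\,dx$:
\[
|I|-\int_Idx-\tfrac1{10}\beta(I)\ge\int_I\eps\Sigma F\,d\zeta-\int_IH\Pi\,dx=\int_IG\,d\zeta+\int_IH\,dQ-\int_IHe\,dt .
\]
By \eqref{eq:ends}, the first integral on the right is $E+O(\eps\delta)$, where $E=\int_{-1}^1G\,d\zeta$. The second equals $[HQ]-\int_IQH'\dot\zeta\,dt$, which is $O(\eps\delta)$ by \eqref{eq:ends}, \eqref{eq:Q} and the Cauchy--Schwarz inequality. The third is $O(a)$.

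The same computation applies to the corresponding arc of $\Gamma_0$. There $Q=0$, and $\zeta=\pm1+O(a)$ at the ends. By \eqref{eq:ode} and $|\xi_0'|\le Ca^2$, its unit tangent is within $O(a^2)$ of $\Theta$. So the equality in \eqref{eq:cal} shows that its length is $\int_Idx+E+O(a)$. Subtracting, we get
\[
\E(I)\ge\tfrac1{10}\beta(I)-C\eps\delta-Ca .
\]
In the original units the error is $C\eps D+Car$, and $ar<a^{1/2}b$. This completes the proof of \eqref{eq:period}.

\subsection{Conclusion}

Add \eqref{eq:initial} and \eqref{eq:period} for $k_1\le k<k_0$. Since $\sum\beta_k\le2\beta$ and $\sum_{k\ge k_1}a_k^{1/2}\le CX^{1/2}$,
\[
\E([0;T(X)])\ge\tfrac1{20}\beta-C(\eps+X^{1/2})\,b ,
\]
with $C$ independent of $\eps$, $X$ and $b$. Let $b\to\beta$. For small $\eps$ and $X$ the right-hand side becomes nonnegative, a contradiction. Hence the part $-X\le x\le X/2$ of $\Gamma_0$ lifts to a shortest path in $G_{4,s}$, and Theorem~\ref{thm:notC1} is proved.\qed

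\end{document}
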